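\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Ao}{\mathring{A}}
\newcommand{\Bo}{\mathring{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ric}{\mathrm{Ric}}

\title[Embeddedness of pinched submanifolds]{Embeddedness of Pinched
Submanifolds and Mean Curvature Flow of Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we consider the embeddedness problem for pinched
submanifolds of arbitrary codimension in space forms. We prove that a
complete immersed submanifold of dimension $n\geq3$ satisfying an optimal
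quadratic pinching condition has no self-intersections. In particular, for
closed Euclidean submanifolds of dimension $n\geq4$, the condition
$|A|^2<a|H|^2$ keeps the mean curvature flow embedded in every codimension
if and only if $a\leq\frac{1}{n-1}$, and in that case the submanifold is an
unknotted sphere. The main step is a sharp extension of the Schoen-Yau
injectivity theorem to conformal immersions of arbitrary codimension.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we ask when a curvature pinching condition prevents a
submanifold, and its mean curvature flow, from intersecting itself. Let
$\FF^{n+d}(c)$ denote the complete simply connected space form of curvature
$c$, and let $F:M^n\rightarrow\FF^{n+d}(c)$ be a smooth immersion of a
connected manifold, with second fundamental form $A$ and mean curvature
vector $H=\mathrm{tr}A$. When $M$ is closed, $F$ is the initial value of a
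unique maximal smooth solution $F_t=F(\cdot,t)$, $t\in[0,T)$, of the mean
curvature flow
\begin{equation}\label{MCF}
\frac{\partial}{\partial t}F(x,t)=H(x,t).
\end{equation}
We call an embedded $n$-sphere \emph{unknotted} if it bounds a smoothly
embedded $(n+1)$-disk.

A theorem going back to Hadamard \cite{Had} says that a closed, locally
strictly convex hypersurface immersed in $\RR^{n+1}$, $n\geq2$, is an
embedded sphere. Versions for the other space forms were given by do
Carmo-Warner \cite{dCW} and Currier \cite{Cur}. Huisken \cite{Hui} proved
that the mean curvature flow contracts such a Euclidean hypersurface to a
round point. In higher codimension, convexity is replaced by quadratic
pinching. Andrews-Baker \cite{AB} showed that a closed submanifold of
$\RR^{n+d}$ with $n\geq4$, $H\neq0$ and $|A|^2\leq\frac1{n-1}|H|^2$ contracts
to a round point. Corresponding convergence theorems are due to Baker
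\cite{Baker} in spheres and to Liu-Xu-Ye-Zhao \cite{LXYZ} in hyperbolic
spaces, and weaker pinching conditions were later found by Lei-Xu
\cite{LX}, Chow \cite{Chow} and Nguyen-Vogiatzi \cite{NV}. These are theorems
about immersions, and they give a regular homotopy to a round sphere. They do
not give an isotopy, because the flow does not preserve embeddedness when
$d\geq2$. Baker pointed out this problem, and remarked that ``a pointwise
pinching condition alone does not seem enough to guarantee the preservation
of embeddedness'' (see the discussion before Proposition 6.11 in
\cite{Baker}). We first show that there is a Hadamard theorem in arbitrary
codimension.

\begin{thrm}\label{thm-embed}
Let $F:M^n\rightarrow\FF^{n+d}(c)$, $n\geq3$, be a complete immersed
submanifold. Suppose that
\begin{equation}\label{pinch}
|A|^2\leq\begin{cases}
\frac{1}{n-1}|H|^2+\frac{n}{n-1}c, \ & c\leq0,\\[2pt]
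\frac{1}{n-1}|H|^2+\frac32c, \ & c>0.
\end{cases}
\end{equation}
Then $F$ is injective and $M$ is simply connected.
\end{thrm}

Applying Theorem \ref{thm-embed} at each time of the flow, we obtain the
following isotopy theorem.

\begin{thrm}\label{thm-flow}
Let $F:M^n\rightarrow\FF^{n+d}(c)$, $n\geq3$, $d\geq1$, be a closed immersed
submanifold with $|H|^2+n^2c>0$. Suppose that
\begin{equation}\label{pinch-flow}
|A|^2\leq\begin{cases}
\frac49|H|^2+\min\{\frac43c,\frac32c\}, \ & n=3,\\[2pt]
\frac{1}{n-1}|H|^2+\min\{\frac32c,2c\}, \ & n\geq4.
\end{cases}
\end{equation}
Then $F_t$ is an embedding for every $t\in[0,T)$, and $F(M)$ is an unknotted
sphere. If $c=0$ and $n\geq4$, then the induced distance $d_t$ satisfies
\begin{equation}\label{chord-flow}
|F_t(p)-F_t(q)|\geq\bigg(1-\sqrt{\frac{n-1}{2(n-2)}}\bigg)d_t(p,q)
\end{equation}
for all $p,q\in M$ and $t\in[0,T)$.
\end{thrm}

The next theorem shows that all constants in (\ref{pinch}) are optimal. For
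$n\geq4$ it shows that $\frac1{n-1}$ is also the exact threshold for the
preservation of embeddedness and for unknottedness.

\begin{thrm}\label{thm-sharp}
Let $n\geq3$.
\begin{enumerate}[\upshape(1)]
\item For every $a>\frac1{n-1}$, the immersions $\Sp^n\rightarrow\RR^{n+2}$
with $|A|^2<a|H|^2$ include one that is not injective, an embedding whose
mean curvature flow fails to be embedded at some time in $(0,T)$, and a
knotted embedding.
\item For every $c$ and every $\epsilon>0$, there is a closed immersed
submanifold of $\FF^{n+3}(c)$ which is not embedded and satisfies
\textup{(\ref{pinch})} with $\epsilon$ added to the right hand side.
\end{enumerate}
\end{thrm}

\begin{remark}
For closed surfaces in $\RR^{2+d}$, the counterpart of Theorem
\ref{thm-embed} is a consequence of the Li-Yau inequality \cite{LY}. Indeed,
$|A|^2<\frac34|H|^2$ and the Gauss-Bonnet formula give $\int_M|H|^2<32\pi$.
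No such argument is available for $n\geq3$, where $\int_M|H|^n$ is unbounded
on thin pinched ellipsoids of revolution. For $n=3$, we do not know whether
the constant $\frac49$ in Theorem \ref{thm-flow} can be raised to $\frac12$.
\end{remark}

Theorem \ref{thm-embed} comes from an argument in conformal geometry. Let
$(M,g)$ have scalar curvature $R$, and let $F:M\rightarrow\Sp^{n+d}$ be a
conformal immersion into the unit sphere. The traceless second fundamental
form $\Ao$ is conformally invariant as a form with values in the normal
bundle. We measure it in an ambient conformal metric that induces $g$, and we
write $|\Ao(v,\cdot)|^2=\sum_j|\Ao(v,e_j)|^2$ for an orthonormal basis
$\{e_j\}$.

\begin{thrm}\label{thm-conf}
Let $(M^n,g)$, $n\geq3$, be a complete Riemannian manifold, and let
$F:M\rightarrow\Sp^{n+d}$, $d\geq0$, be a conformal immersion. Suppose that
\begin{equation}\label{pinch-conf}
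R\geq n(n-2)|\Ao|^2,
\end{equation}
or, more generally, that
\begin{equation}\label{pinch-op}
R+|\Ao|^2\geq n(n-1)|\Ao(v,\cdot)|^2\quad\text{for all unit vectors }v.
\end{equation}
Then $F$ is injective and $M$ is simply connected.
\end{thrm}

\begin{remark}
For $d=0$ the hypothesis is $R\geq0$, and the statement is known. It is the
injectivity assertion in the Liouville theorem of Schoen-Yau \cite{SY}, whose
proof in full generality was completed by Lesourd-Unger-Yau \cite{LUY} and
Chodosh-Li \cite{CL}. Our proof uses neither minimal hypersurfaces nor a
positive mass theorem. By Theorem \ref{thm-sharp} and the Gauss equation, the
constant $n(n-2)$ is optimal.
\end{remark}

Theorem \ref{thm-conf} also applies to the pinching conditions of Chow and
Lei-Xu.

\begin{cor}\label{cor-other}
Let $F:M^n\rightarrow\FF^{n+d}(c)$ be a closed immersed submanifold
satisfying one of the following conditions.
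\begin{enumerate}[\upshape(1)]
\item $c=0$, $n\geq10$ and
$|\Ao|^2+n|\Ao(v,\cdot)|^2\leq\frac1{n-1}|H|^2$ for all unit vectors $v$.
\item $c<0$, $n\geq6$, $|H|^2+n^2c>0$ and
\[
|A|^2<\alpha(n,|H|,c):=nc+\frac{n|H|^2}{2(n-1)}
-\frac{n-2}{2(n-1)}\sqrt{|H|^4+4(n-1)c|H|^2}.
\]
\end{enumerate}
Then $F_t$ is an embedding for every $t\in[0,T)$, and $F(M)$ is an unknotted
sphere.
\end{cor}

Since the metric in Theorem \ref{thm-conf} may be chosen freely in its
conformal class, we also get an integral criterion.

\begin{cor}\label{cor-int}
There is an explicit constant $C(n)>0$ such that every closed immersed
submanifold $M^n$ of $\FF^{n+d}(c)$, $n\geq3$, $d\geq1$, with
$\int_M|\Ao|^nd\mu\leq C(n)$ is embedded. For $d\leq2$ one may take $C(n)$ to
be the volume $\omega_n$ of the unit ball of $\RR^n$.
\end{cor}

The proof compares two inequalities along a minimal geodesic joining two
preimages of one point. The first expresses that the image of the geodesic
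closes up. It is an integral form of the criterion of Chuaqui-Gevirtz
\cite{CG} for a curve to be simple, which is based on Ahlfors' Schwarzian
derivative \cite{Ahl}. Osgood-Stowe \cite{OS} and Stowe \cite{Sto} used
inequalities of this kind along geodesics to prove injectivity of conformal
maps and immersions under bounds for a Schwarzian tensor. We assume no such
bound. Its place is taken by the second variation of length, which by the
Gauss equation involves the same potential.

\section{Basic equations}

Let $F:(M^n,g)\rightarrow\Sp^{n+d}\subset\RR^{n+d+1}$ be a conformal
immersion, so that $g=e^{2u}F^*g_{\Sp}$ for a smooth function $u$. By our
convention, $|\Ao(v,w)|$ is $e^u$ times the Euclidean length of $\Ao(v,w)$,
and orthonormal frames refer to $g$. Set
\[
\Lambda=\frac{R+|\Ao|^2}{n(n-1)}.
\]
Then (\ref{pinch-op}) reads $|\Ao(v,\cdot)|^2\leq\Lambda$. Each
$\FF^{n+d}(c)$ is conformal to an open subset of $\Sp^{n+d}$, so isometric
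immersions into space forms are included. For these, the Gauss equation gives
\begin{equation}\label{Lambda}
\Lambda=\frac{|H|^2}{n^2}+c,\qquad
n\Lambda-(n-1)|\Ao|^2=|H|^2+nc-(n-1)|A|^2.
\end{equation}

Given a unit vector $v$, choose an orthonormal basis with $e_1=v$, and put
\[
\sigma(v)=\sum_{j\geq2}|\Ao(v,e_j)|^2,\qquad
D(v)=\frac n2\big(\Lambda-|\Ao(v,\cdot)|^2\big)+\frac{n-2}{2}\sigma(v).
\]
As $\sum_{j\geq2}\Ao(e_j,e_j)=-\Ao(v,v)$, the Cauchy-Schwarz inequality
yields
\begin{equation}\label{op}
|\Ao|^2\geq\frac{n}{n-1}|\Ao(v,v)|^2+2\sigma(v)
\geq\frac n{n-1}|\Ao(v,\cdot)|^2.
\end{equation}
Condition (\ref{pinch-conf}) is equivalent to $n\Lambda\geq(n-1)|\Ao|^2$.
Hence it implies (\ref{pinch-op}).

We use the classical light cone model (see \cite{AD}). Equip
$\RR\times\RR^{n+d+1}$ with the Lorentzian product
$\langle(x_0,x),(y_0,y)\rangle=-x_0y_0+x\cdot y$, and define
\[
X=e^u(1,F).
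\]
Then $\langle X,X\rangle=0$ and $\langle dX,dX\rangle=g$. Moreover,
\begin{equation}\label{chord}
-2\langle X(p),X(q)\rangle=e^{u(p)+u(q)}|F(p)-F(q)|^2.
\end{equation}
Since $X$ is a nonzero null vector, we have
\begin{equation}\label{null}
\langle W,W\rangle\geq0\ \text{ whenever }\ \langle W,X\rangle=0,
\ \text{ with equality only if }\ W\in\RR X.
\end{equation}
Let $B=\nabla^2X$ be the second fundamental form of $X$, and write
$B=\Bo+g\otimes Y$ with $Y=\frac1n\mathrm{tr}B$.

\begin{lem}\label{lem-B}
For all tangent vectors $v,w$, we have
\[
\langle B(v,w),X\rangle=-g(v,w),\qquad
\langle\Bo(v,w),\Bo(v,w)\rangle=|\Ao(v,w)|^2.
\]
If $\Ao(v,w)=0$, then $\Bo(v,w)\in\RR X$.
\end{lem}

\begin{proof}
The first identity follows by differentiating $\langle X,X\rangle=0$ twice.
Since $dX=X\,du+e^u(0,dF)$, the space $\mathcal E=\RR X\oplus dX(TM)$
contains $(0,dF(TM))$. Differentiating once more, we get
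\[
B(v,w)\equiv e^u\big(0,A(v,w)-e^{-2u}g(v,w)F\big)\pmod{\mathcal E},
\]
where $A$ is the second fundamental form of $F$ in the unit sphere. Thus
$\Bo(v,w)-e^u(0,\Ao(v,w))\in\mathcal E$. Both terms are orthogonal to
$dX(TM)$, so their difference is a multiple of $X$. The lemma follows,
because $X$ is null and orthogonal to $(0,\Ao(v,w))$.
\end{proof}

Lower bounds for the Ricci curvature of a pinched submanifold are well known,
see for example \cite{SX}. We need a form that retains the curvature of the
geodesics.

\begin{lem}\label{lem-Ric}
Let $v$ be a unit vector and $b=B(v,v)$. Then
\begin{equation}\label{Ric}
\Ric(v,v)=\frac{n-2}{2}\langle b,b\rangle+D(v).
\end{equation}
For an isometric immersion into $\RR^{n+d}$, we have
\begin{equation}\label{Ric-E}
\Ric(v,v)=\frac{n-2}{2}|A(v,v)|^2+D(v).
\end{equation}
\end{lem}

\begin{proof}
By the Gauss equation for $X$ and Lemma \ref{lem-B},
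\[
\Ric(v,v)=n\langle Y,b\rangle-\langle b,b\rangle-\sigma(v),\qquad
R=n(n-1)\langle Y,Y\rangle-|\Ao|^2.
\]
So $\langle Y,Y\rangle=\Lambda$. Since $b-Y=\Bo(v,v)$, we have
\[
2\langle Y,b\rangle=\langle b,b\rangle+\Lambda-|\Ao(v,v)|^2
=\langle b,b\rangle+\Lambda-|\Ao(v,\cdot)|^2+\sigma(v),
\]
and (\ref{Ric}) follows. The same computation with $A$ and $\frac1nH$ in
place of $B$ and $Y$ gives (\ref{Ric-E}).
\end{proof}

Finally, let $\gamma:[0,\ell]\rightarrow M$ be a minimal geodesic. All
geodesics will have unit speed. Summing the second variation formula over
$n-1$ parallel orthonormal fields normal to $\gamma$, we have
\begin{equation}\label{second}
\int_0^\ell\Ric(\gamma',\gamma')\phi^2ds\leq(n-1)\int_0^\ell\phi'^2ds
\end{equation}
for every Lipschitz function $\phi$ with $\phi(0)=\phi(\ell)=0$.

\section{An integral inequality along minimal geodesics}

We call a minimal geodesic $\gamma:[0,\ell]\rightarrow M$, $\ell>0$,
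\emph{returning} if $F(\gamma(s))=F(\gamma(0))$ holds exactly for $s=0$ and
$s=\ell$. An immersion is locally injective. So every minimal geodesic
between two distinct points with the same image has a returning initial
segment.

Let $\gamma$ be returning. We write $X$ for $X\circ\gamma$, so that
$b=B(\gamma',\gamma')=X''$, and we set
\[
Z=X(0),\qquad\phi=\sqrt{-2\langle X,Z\rangle}.
\]
By (\ref{chord}), $\phi^2$ is positive on $(0,\ell)$ and vanishes to exactly
second order at both ends. Hence $\phi$ is smooth on $[0,\ell]$ and
$\phi(0)=\phi(\ell)=0$. On $(0,\ell)$ we define
\begin{equation}\label{W}
U=X-Z-\phi\phi'X',\qquad W=\frac\phi2\,b+\frac1\phi\,U.
\end{equation}

\begin{lem}\label{lem-curve}
We have $\langle W,X\rangle=0$, hence $\langle W,W\rangle\geq0$, and
\begin{equation}\label{curve}
\frac14\int_0^\ell\langle b,b\rangle\phi^2ds
=\int_0^\ell\big(\phi'^2+\langle W,W\rangle\big)ds.
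\end{equation}
\end{lem}

\begin{proof}
We know that $\langle X',X'\rangle=1$,
$\langle X',X\rangle=\langle X',b\rangle=0$ and $\langle b,X\rangle=-1$. By
the definition of $\phi$,
\[
\langle X,Z\rangle=-\frac12\phi^2,\qquad\langle X',Z\rangle=-\phi\phi',\qquad
\langle b,Z\rangle=-(\phi\phi')'.
\]
Since $X$ and $Z$ are null, it follows that
\[
\langle U,X\rangle=\frac12\phi^2,\qquad
\langle U,U\rangle=\phi^2(1-\phi'^2),\qquad
\langle U,b\rangle=(\phi\phi')'-1.
\]
Thus $\langle W,X\rangle=0$, and $\langle W,W\rangle\geq0$ by (\ref{null}).
Furthermore,
\[
\langle W,W\rangle=\frac14\langle b,b\rangle\phi^2+(\phi\phi')'-\phi'^2.
\]
Integrating over $[0,\ell]$, we obtain (\ref{curve}).
\end{proof}

\begin{prop}\label{prop-key}
Along every returning geodesic,
\begin{equation}\label{key}
(n-3)\int_0^\ell\phi'^2ds+2(n-2)\int_0^\ell\langle W,W\rangle ds
+\int_0^\ell D(\gamma')\phi^2ds\leq0
\end{equation}
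and
\begin{equation}\label{key2}
\int_0^\ell\Big(\Ric(\gamma',\gamma')
-\frac{n-1}{4}\langle b,b\rangle\Big)\phi^2ds\leq0.
\end{equation}
\end{prop}

\begin{proof}
By (\ref{Ric}) and (\ref{curve}), the left hand side of (\ref{second}) equals
\[
2(n-2)\int_0^\ell\big(\phi'^2+\langle W,W\rangle\big)ds
+\int_0^\ell D(\gamma')\phi^2ds.
\]
This gives (\ref{key}). By Lemma \ref{lem-curve}, the right hand side of
(\ref{second}) is at most $\frac{n-1}4\int_0^\ell\langle b,b\rangle\phi^2ds$,
which gives (\ref{key2}).
\end{proof}

\section{Embeddedness of pinched submanifolds}

Under (\ref{pinch-op}), each term in (\ref{key}) is nonnegative. This proves
Theorem \ref{thm-conf} at once for $n\geq4$. For $n=3$ we have to examine the
case of equality.

\begin{proof}[Proof of Theorem \ref{thm-conf}]
It is enough to prove that $F$ is injective. Indeed, the hypotheses pass to
the universal cover, and injectivity of the lifted immersion forces the
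covering to be trivial.

Suppose that $F$ is not injective, and let $p$ be a point whose fiber
$F^{-1}(F(p))$ contains another point. The fiber is closed and discrete, and
$M$ is complete. So we may choose $q\neq p$ in the fiber nearest to $p$. Then
every minimal geodesic from $p$ to $q$ is returning. By (\ref{pinch-op}),
\begin{equation}\label{Dpos}
D(v)\geq\frac{n-2}{2}\sigma(v)\geq0.
\end{equation}
For $n\geq4$ this contradicts (\ref{key}), since $\phi$ is not constant.

Now let $n=3$, and let $K$ be the union of all minimal geodesics from $p$ to
$q$. It is a compact set.

\emph{Case 1: $K\neq M$.} Choose a compact smooth domain $\Omega\neq M$
containing $K$ in its interior. Solving $\Delta f=-1$ on $\Omega$ with zero
boundary values and cutting off, we obtain $f\in C_c^\infty(M)$ with
$\Delta f<0$ on a neighborhood $\mathcal O$ of $K$. For small $\epsilon>0$,
the metric $g_\epsilon=\psi^4g$ with $\psi=1+\epsilon f$ is complete and has
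scalar curvature $\psi^{-4}(R-8\psi^{-1}\Delta\psi)$. The quantities
$|\Ao|^2$ and $\max_{|v|=1}|\Ao(v,\cdot)|^2$ are multiplied by $\psi^{-4}$.
So $g_\epsilon$ satisfies (\ref{pinch-op}) strictly on $\mathcal O$.

As $\epsilon\rightarrow0$, minimal $g_\epsilon$-geodesics from $p$ to $q$
subconverge uniformly to a minimal $g$-geodesic. Hence one of them lies in
$\mathcal O$. Along its returning initial segment we have $D>0$ for the
metric $g_\epsilon$, which contradicts (\ref{key}).

\emph{Case 2: $K=M$.} Then $M$ is closed. Every unit vector $v\in T_pM$ is
the initial vector of a minimal geodesic $\gamma$ from $p$ to $q$, because
$\exp_p(sv)\in K$ for small $s>0$. By (\ref{key}), (\ref{Dpos}) and
(\ref{null}),
\[
W\in\RR X\ \text{ on }(0,\ell),\qquad\sigma(\gamma')=0\ \text{ on }[0,\ell].
\]
In particular, $\Ao_p(v,w)=0$ for all orthogonal $v,w\in T_pM$. As $\Ao$ is
symmetric and traceless, this means $\Ao_p=0$. By Lemma \ref{lem-B},
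$B_p(v,v)\in Y(p)+\RR Z$.

Let $e_1=\gamma',e_2,e_3$ be a parallel orthonormal frame along $\gamma$. For
$0<s<\ell$ consider
\[
V(s)=\mathrm{span}\{Z,X,dX(e_1),dX(e_2),dX(e_3)\}.
\]
This space has dimension five, since $\langle Z,X\rangle\neq0$. The
derivatives of the five generators lie in $V(s)$. For $Z$ and $X$ this is
clear. For $j=2,3$, we have $(dX(e_j))'=\Bo(e_1,e_j)\in\RR X$ by Lemma
\ref{lem-B}. Finally, $(dX(e_1))'=b\in V(s)$ by (\ref{W}). Therefore $V(s)$
is independent of $s$. Letting $s\rightarrow0$, we see that it contains $Z$,
$dX(T_pM)$ and $B_p(v,v)$. So it is equal to
\[
V_0=\RR Z\oplus\RR Y(p)\oplus dX(T_pM).
\]
Since $\langle Z,Y(p)\rangle=-1$, this is a Lorentzian subspace of dimension
five, and it does not depend on $v$. As $K=M$, we conclude that
$X(M)\subset V_0$. The null lines of $V_0$ form a round $3$-sphere in
$\Sp^{3+d}$, and $F$ is a local diffeomorphism from the closed manifold $M$
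to this sphere. Thus $F$ is a diffeomorphism onto it, which contradicts
$F(p)=F(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-embed}]
If $c\leq0$ or $n=3$, then (\ref{pinch}) is equivalent to (\ref{pinch-conf})
by (\ref{Lambda}), and Theorem \ref{thm-conf} applies.

Let $c>0$ and $n\geq4$. We may take $c=1$ and $u=0$. For a unit vector $v$ we
then have $b=(0,A(v,v)-F)$ and $\langle b,b\rangle=|A(v,v)|^2+1$. From
(\ref{op}), (\ref{Lambda}) and (\ref{pinch}) we get
\[
D(v)\geq\frac12\big(n\Lambda-(n-1)|\Ao|^2\big)+\frac{n-2}2\sigma(v)
\geq-\frac{n-3}{4}+\frac{n-2}2\sigma(v).
\]
Hence, by (\ref{Ric}),
\[
\Ric(v,v)-\frac{n-1}4\langle b,b\rangle
\geq\frac{n-3}{4}|A(v,v)|^2+\frac{n-2}2\sigma(v).
\]
If the right hand side vanishes, then $A(v,\cdot)=0$, and the left hand side
is $\frac34(n-1)$ by the Gauss equation. So the left hand side is always
positive. By (\ref{key2}) there is no returning geodesic, and $F$ is
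injective. Simple connectivity follows as before.
\end{proof}

To prove the integral criterion, we treat $R-n(n-2)|\Ao|^2$ as a modified
scalar curvature, in the manner of Gursky \cite{Gur}.

\begin{proof}[Proof of Corollary \ref{cor-int}]
The integral $\int_M|\Ao|^nd\mu$ is conformally invariant. After a
stereographic projection from a point outside the image, we may assume that
$c=0$. The Sobolev inequality
\begin{equation}\label{MS}
S\Big(\int_M\psi^{\frac n{n-1}}d\mu\Big)^{\frac{n-1}n}
\leq\int_M\sqrt{|\nabla\psi|^2+|H|^2\psi^2}\,d\mu
\end{equation}
holds for positive smooth $\psi$ with an explicit constant $S=S(n)>0$, by
Michael-Simon \cite{MS}. For $d\leq2$ it holds with $S=n\omega_n^{1/n}$, by
Brendle \cite{Bre}. We take $C(n)=(S/n)^n$.

Let $f>0$ be a first eigenfunction of the operator
\[
-\frac{4(n-1)}{n-2}\Delta+R-n(n-2)|\Ao|^2
=-\frac{4(n-1)}{n-2}\Delta+\frac{n-1}{n}|H|^2-(n-1)^2|\Ao|^2,
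\]
with eigenvalue $\lambda$, normalized by $\int_Mf^{\frac{2n}{n-2}}d\mu=1$.
Taking $\psi=f^{\frac{2(n-1)}{n-2}}$ in (\ref{MS}) and using the
Cauchy-Schwarz inequality, we find
\[
S^2\leq\int_M\Big(\frac{4(n-1)^2}{(n-2)^2}|\nabla f|^2+|H|^2f^2\Big)d\mu.
\]
By H\"older's inequality, $\int_M|\Ao|^2f^2d\mu\leq S^2/n^2$. Since
$\frac{n-1}n\geq\frac{n-2}{n-1}$, we obtain
\[
\lambda\int_Mf^2d\mu\geq\Big(\frac{n-2}{n-1}-\frac{(n-1)^2}{n^2}\Big)S^2
=\frac{n^2-3n+1}{n^2(n-1)}S^2>0.
\]
For the metric $f^{\frac4{n-2}}g$, the function $R-n(n-2)|\Ao|^2$ equals
$\lambda f^{-\frac4{n-2}}>0$. So $F$ is injective by Theorem \ref{thm-conf}.
\end{proof}

In Euclidean space the same method gives a chord-arc estimate.

\begin{prop}\label{prop-chord}
Let $F:M^n\rightarrow\RR^{n+d}$, $n\geq4$, be a complete immersed submanifold
with $|\Ao(v,\cdot)|\leq\frac1n|H|$ for all unit vectors $v$. Then
\[
|F(p)-F(q)|\geq\bigg(1-\sqrt{\frac{n-1}{2(n-2)}}\bigg)d(p,q)
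\]
for all $p,q\in M$. In particular, $F$ is a proper embedding.
\end{prop}

\begin{proof}
By (\ref{Lambda}) and Theorem \ref{thm-conf}, $F$ is injective. Let
$\gamma:[0,\ell]\rightarrow M$ be a minimal geodesic from $p$ to $q\neq p$,
and set $x=F\circ\gamma$. Pick $s_0\in(0,\ell)$ with
$|x(s_0)-x(0)|=|x(s_0)-x(\ell)|$. Define $y=x-x(0)$ on $[0,s_0]$ and
$y=x-x(\ell)$ on $(s_0,\ell]$. Then $\phi=|y|$ is Lipschitz and vanishes
exactly at the ends. Integrating
$\langle x',y\rangle'=1+\langle x'',y\rangle$ over the two intervals, we get
\[
\ell+\int_0^\ell\langle x'',y\rangle ds=\langle x'(s_0),x(\ell)-x(0)\rangle
\leq|F(p)-F(q)|.
\]
As $x''\perp x'$, we have
$|\langle x'',y\rangle|\leq|x''|\phi\sqrt{1-\phi'^2}$. Put
$I=\int_0^\ell\phi'^2ds$. Since $x''=A(\gamma',\gamma')$ and $D\geq0$,
(\ref{Ric-E}) and (\ref{second}) give
$\int_0^\ell|x''|^2\phi^2ds\leq\frac{2(n-1)}{n-2}I$. Therefore
\[
\ell-|F(p)-F(q)|\leq\sqrt{\frac{2(n-1)}{n-2}I(\ell-I)}
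\leq\sqrt{\frac{n-1}{2(n-2)}}\;\ell.\qedhere
\]
\end{proof}

\section{Embeddedness along the mean curvature flow}

We first check that (\ref{pinch-flow}) is preserved. The computation is that
of \cite{AB,Baker} and \cite[Lemma 3.1]{LXYZ}. We include it because our
constant for $c>0$ and $n\geq4$ is smaller than the one in their convergence
theorem.

\begin{lem}\label{lem-pres}
If a closed submanifold satisfies \textup{(\ref{pinch-flow})}, then so does
its mean curvature flow for all $t\in[0,T)$.
\end{lem}

\begin{proof}
Write (\ref{pinch-flow}) as $Q:=|A|^2-a|H|^2-\beta c\leq0$, and set
$\theta=\frac1{na-1}$. The constants are
\[
(\theta,\beta)=\begin{cases}
(3,\frac32), & n=3,\ c\leq0,\\
(n-1,2), & n\geq4,\ c\leq0,
\end{cases}\qquad
(\theta,\beta)=\begin{cases}
(3,\frac43), & n=3,\ c>0,\\
(n-1,\frac32), & n\geq4,\ c>0.
\end{cases}
\]
At a given point, take a unit normal $\nu$ with $H=|H|\nu$, and put
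\[
x=|\langle\Ao,\nu\rangle|^2,\qquad y=|\Ao|^2-x,\qquad z=\frac1n|H|^2.
\]
We recall from \cite{AB,Baker,LXYZ} that
\begin{align*}
\Big(\frac{\partial}{\partial t}-\Delta\Big)|A|^2
&\leq-2|\nabla A|^2+2(x+z)^2+8xy+3y^2+4c|H|^2-2nc|A|^2,\\
\Big(\frac{\partial}{\partial t}-\Delta\Big)|H|^2
&=-2|\nabla H|^2+2nz(x+z)+2nc|H|^2,
\end{align*}
and that $|\nabla A|^2\geq\frac3{n+2}|\nabla H|^2$. Since
$a\leq\frac3{n+2}$, it follows that
\[
\frac12\Big(\frac{\partial}{\partial t}-\Delta\Big)Q\leq
(x+z)\Big(x-\frac z\theta\Big)+4xy+\frac32y^2
-nc\Big(x+y+\frac z\theta\Big).
\]
We substitute $z=\theta(x+y-\beta c-Q)$. The right hand side becomes a
polynomial in $x,y,Q$, whose value at $Q=0$ is
\[
P=(3-\theta)xy+\big((1+\theta)\beta-2n\big)cx-\Big(\theta-\frac32\Big)y^2
+(\theta\beta-n)(2cy-\beta c^2).
\]
In all four cases $\theta\geq3$ and $\theta\beta\geq n$. If $c\leq0$, then
$(1+\theta)\beta=2n$, and every term of $P$ is nonpositive. If $c>0$, then
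$(1+\theta)\beta\leq2n$ and $2cy-\beta c^2\leq y^2/\beta$, so
$P\leq(\frac32-\frac n\beta)y^2\leq0$. Hence
$(\frac\partial{\partial t}-\Delta)Q\leq C|Q|$ on each compact time interval,
and the maximum principle gives $Q\leq0$.
\end{proof}

We use the following convergence theorem, which collects the results of
\cite{AB,Baker,LXYZ}; see \cite[Theorem 1.4]{LXYZ}. Convergence to a round
point $o$ means that $F_t(M)$ tends to $o$, and that suitable rescalings in
normal coordinates at $o$ converge smoothly, up to reparametrization, to a
round sphere.

\begin{thrm}[\cite{AB,Baker,LXYZ}]\label{thm-known}
Let $F:M^n\rightarrow\FF^{n+d}(c)$ be a closed immersed submanifold with
$|H|^2+n^2c>0$. Suppose that either $n=3$ and \textup{(\ref{pinch-flow})}
holds, or $n\geq4$ and $|A|^2\leq\frac1{n-1}|H|^2+2c$. Then the mean
curvature flow converges to a round point, or else $c>0$, $T=\infty$ and the
flow converges smoothly to a totally geodesic sphere.
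\end{thrm}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
Condition (\ref{pinch-flow}) implies (\ref{pinch}). By Lemma \ref{lem-pres}
and Theorem \ref{thm-embed}, each $F_t$ is an injective immersion of a closed
manifold, hence an embedding. If $c=0$ and $n\geq4$, then (\ref{op}) gives
$|\Ao(v,\cdot)|\leq\frac1n|H|$, and (\ref{chord-flow}) follows from
Proposition \ref{prop-chord}.

Theorem \ref{thm-known} applies to $F$. So for $t_1$ close to $T$, the
embedding $F_{t_1}$ is $C^1$-close to a parametrization of a totally geodesic
sphere, or of a round sphere in rescaled normal coordinates. Embeddings
sufficiently $C^1$-close to a given one are carried to it by an ambient
isotopy supported near its image. Thus $F_{t_1}(M)$ is an unknotted sphere.
By the isotopy extension theorem, the isotopy $F_t$, $0\leq t\leq t_1$, is
induced by ambient diffeomorphisms. Hence $F(M)$ is unknotted as well.
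\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-other}]
Each of the two conditions is preserved by the flow and implies convergence
to a round point. This is \cite[Theorem A]{Chow} in case (1), and it is
proved in \cite{LX} in case (2). By the preceding proof, it remains to check
that the conditions imply injectivity.

In case (1), (\ref{op}) gives
$\frac{n^2}{n-1}|\Ao(v,\cdot)|^2\leq\frac1{n-1}|H|^2$, which is
(\ref{pinch-op}). In case (2),
\[
\frac{|H|^2+nc}{n-1}-\alpha(n,|H|,c)
=\frac{n-2}{2(n-1)}\Big(\sqrt{|H|^4+4(n-1)c|H|^2}-|H|^2-2nc\Big).
\]
This is positive, because
\[
|H|^4+4(n-1)c|H|^2-(|H|^2+2nc)^2=-4c(|H|^2+n^2c)>0.
\]
So (\ref{pinch}) holds.
\end{proof}

\section{Sharpness of the pinching conditions}

The examples for the first part of Theorem \ref{thm-sharp} are thin versions
of Artin's spun knots \cite{Art}.

\begin{proof}[Proof of Theorem \ref{thm-sharp} \textup{(1)}]
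Let $\zeta:[0,L]\rightarrow\RR^2$ be a unit speed curve with finitely many
self-intersections, all of them transverse double points. We require $\zeta$
to be straight and free of crossings near its ends. Let $\rho$ be a positive
smooth function on $(0,L)$, equal to $\sqrt s$ near $0$ and to $\sqrt{L-s}$
near $L$. For $\epsilon>0$ put $r=\epsilon\rho$ and
\begin{equation}\label{spun}
F(s,\omega)=(\zeta(s),r(s)\omega)\in\RR^2\times\RR^n,\qquad
\omega\in\Sp^{n-1}.
\end{equation}
Near each end the image is a paraboloid of revolution in an $(n+1)$-plane, so
$F$ defines a smooth immersion of $\Sp^n$. It is an embedding if and only if
the arc $\Gamma=(\zeta,r)$ in $\RR^3_+=\RR^2\times[0,\infty)$ is simple.

A hypersurface with principal curvatures $\lambda,\mu,\dots,\mu$ satisfies
\begin{equation}\label{rot}
\frac{|H|^2}{n-1}-|A|^2=2\lambda\mu-\frac{n-2}{n-1}\lambda^2.
\end{equation}
On the two paraboloids $0<\lambda\leq\mu$, so $|A|^2<\frac1{n-1}|H|^2$ there
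for every $\epsilon$. On the remaining compact interval, let $e_1$ be tangent
to $\Gamma$ and let $e_2,\dots,e_n$ be tangent to $\Sp^{n-1}$. Then
$A(e_1,e_1)$ is the curvature vector of $\Gamma$, which stays bounded as
$\epsilon\rightarrow0$. For $j,k\geq2$ we have $A(e_1,e_j)=0$ and
$A(e_j,e_k)=-\delta_{jk}r^{-1}(0,\omega)^\perp$, where
$|(0,\omega)^\perp|\rightarrow1$. So $|A|^2/|H|^2\rightarrow\frac1{n-1}$
uniformly on this interval. Hence, for any $\zeta$ and $\rho$, we have
$|A|^2<a|H|^2$ everywhere once $\epsilon$ is small.

First let $\zeta$ have exactly one crossing $\zeta(s_1)=\zeta(s_2)$, and
choose $\rho$ with
\[
\rho(s_1)=\rho(s_2),\qquad\rho'(s_1)=\rho'(s_2)=0,\qquad
\rho''(s_1)<\rho''(s_2).
\]
Then $F$ is not injective. This is the first example.

By uniqueness, the flow of this $F$ is $O(n)$-equivariant. So for $0<s<L$ it
has the form (\ref{spun}), with $\zeta$ and $r$ depending on $t$. The
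transverse crossing persists for a short time, at parameters $s_1(t)$ and
$s_2(t)$. Set
\[
h(t)=r(s_1(t),t)-r(s_2(t),t).
\]
At $(s_i,0)$ we have $\partial_sr=0$, and (\ref{MCF}) gives
$\partial_tr=\partial_s^2r-\frac{n-1}r$. Thus $h(0)=0$ and
$h'(0)=\epsilon(\rho''(s_1)-\rho''(s_2))<0$. Fix a small $t_0>0$ with
$h(t_0)<0$. Now add to $\rho$ a small nonnegative bump function which is
supported near $s_1$ and positive at $s_1$. The new immersion is an embedding
with $|A|^2<a|H|^2$. By continuous dependence on the initial value, its flow
exists on $[0,t_0]$ and retains the crossing, and the new function $h$
satisfies $h(0)>0>h(t_0)$. At a zero of $h$ the flow is not embedded. This is
the second example.

Finally, let $\zeta$ be a trefoil diagram cut open along an outer edge, and
choose $\rho$ so that $\Gamma$ has the over and under crossings of the
trefoil. Then $F$ is an embedding, and $\pi_1(\RR^3_+\setminus\Gamma)$ is the
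trefoil group. The map
\[
\RR^{n+2}\setminus F(\Sp^n)\rightarrow\RR^3_+\setminus\Gamma,\qquad
(x,y)\mapsto(x,|y|),
\]
has the section $(x,r)\mapsto(x,r\omega_0)$ for a fixed
$\omega_0\in\Sp^{n-1}$. So it is surjective on fundamental groups, and
$\pi_1(\RR^{n+2}\setminus F(\Sp^n))$ is not abelian. For an unknotted sphere
this group is $\mathbb Z$. Hence $F(\Sp^n)$ is knotted.
\end{proof}

\begin{remark}
We may shrink the first and third examples and place them in $\FF^{n+2}(c)$
by normal coordinates. Then $|H|\rightarrow\infty$, while $|A|^2/|H|^2$ tends
uniformly to its Euclidean value. So for every $c$, no lower order term can
compensate for an increase of the coefficient $\frac1{n-1}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-sharp} \textup{(2)}]
The connected double cover of
$\Sp^1(\rho)\times\Sp^{n-1}(1)\subset\RR^{n+2}$ is not embedded, and it
satisfies
\[
|A|^2-\frac{|H|^2}{n-1}=\frac{n-2}{(n-1)\rho^2}.
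\]
If $c<0$, we regard $\RR^{n+2}$ as a horosphere in $\FF^{n+3}(c)$. This adds
$-nc$ to $|A|^2$ and $-n^2c$ to $|H|^2$, hence it adds $\frac n{n-1}c$ to the
difference above. Taking $\rho$ large settles the case $c\leq0$.

For $c>0$ we may assume that $c=1$. We construct a thin rotation hypersurface
of $\Sp^{n+1}$ which winds more than once around a great circle. Fix
$\theta\in(\frac34,1)$ with $2\theta<\frac32+\epsilon$. Let $\chi$ be a smooth
odd function which is concave on $[0,\infty)$ and equal to $1$ on
$[1,\infty)$. For small $\delta>0$ put $r_0=\delta/\sqrt{1-\theta}$ and
\[
k(r)=\sqrt{1-\delta^2-\theta r^2},\qquad m(r)=\chi(r/\delta^2)k(r),\qquad
G(r)=1-r^2-m(r)^2.
\]
Then $G$ is even, $G(0)=1$, and $G\geq\delta^2-(1-\theta)r^2$ on $[0,r_0]$,
with equality for $r\geq\delta^2$. Let $r(s)$ solve $r''=\frac12G'(r)$ with
$r(0)=r_0$ and $r'(0)=0$. This function is even and satisfies $r'^2=G(r)$. It
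equals $r_0\cos(\sqrt{1-\theta}\,s)$ until it drops to $\delta^2$, and it
first reaches zero at some $s=\pm L$. Define $\psi$ by $\psi(0)=0$ and
$\psi'=m(r)/(1-r^2)$, and set
\[
F(s,\omega)=\big(\sqrt{1-r^2}\,e^{i\psi},r\omega\big)\in\Sp^{n+1}
\subset\mathbb C\times\RR^n,\qquad|s|\leq L.
\]
The induced metric is $ds^2+r^2g_{\Sp^{n-1}}$. Near each end, $\psi$ is a
smooth even function of $r$, because $m$ is odd. So $F$ is a smooth immersion
of $\Sp^n$.

The Gauss equations $1+\mu^2=(1-r'^2)/r^2$ and $1+\lambda\mu=-r''/r$ show
that the principal curvatures are $\mu=m/r$, with multiplicity $n-1$, and
$\lambda=dm/dr=\lambda_1-\lambda_2$, where
\[
\lambda_1=\delta^{-2}\chi'k,\qquad\lambda_2=\theta r\chi/k.
\]
By the concavity of $\chi$, we have $0\leq\lambda_1\leq\mu$. Also
$\lambda_2\geq0$ and $\lambda_2\mu=\theta\chi^2\leq\theta$. Hence
(\ref{rot}) gives
\begin{align*}
\frac{|H|^2}{n-1}-|A|^2\geq2\lambda\mu-\lambda^2
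&=\lambda_1(2\mu-\lambda_1)+2\lambda_1\lambda_2-2\lambda_2\mu-\lambda_2^2\\
&\geq-2\theta-O(\delta^2).
\end{align*}
So $|A|^2<\frac1{n-1}|H|^2+\frac32+\epsilon$ for small $\delta$.

As $\delta\rightarrow0$, the length of the interval
$\{s\in[0,L]:r(s)\geq\delta^2\}$ tends to
$\frac{\pi}{2\sqrt{1-\theta}}>\pi$, and $\psi'\rightarrow1$ uniformly on it.
Thus, for small $\delta$, there is $s_*\in(0,L)$ with $\psi(s_*)=\pi$. Since
$r$ is even and $\psi$ is odd in $s$, we have
$F(s_*,\omega)=F(-s_*,\omega)$. Therefore $F$ is not an embedding.
\end{proof}

\begin{remark}
For $c>0$ and $n\geq4$, the last example can be chosen to satisfy Baker's
condition $|A|^2\leq\frac1{n-1}|H|^2+2c$. Its flow converges by Theorem
\ref{thm-known}, although it is not embedded. So the pinching condition of
Theorem \ref{thm-known} for $n\geq4$ implies embeddedness precisely when
$c\leq0$.
\end{remark}

\end{document}
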